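\documentclass[11pt,letterpaper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathop{\rm E}\nolimits}
\newcommand{\one}{\mathbf{1}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\OS}{\mathrm{OS}}
\newcommand{\OXS}{\mathrm{OXS}}
\newcommand{\GS}{\mathrm{GS}}
\newcommand{\XOS}{\mathrm{XOS}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\pay}{\mathrm{pay}}
\newcommand{\pgraph}[1]{\paragraph{#1.}}

\begin{document}

\title{Coarse Correlated Equilibria of Simple Combinatorial Auctions\\ Are Intractable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Welfare guarantees for simple combinatorial auctions are commonly proved for coarse correlated equilibria, on the grounds that bidders can compute or learn them. We show that subadditive bidders cannot. Consider the VCG mechanism without overbidding, with bids restricted to any class between additive and gross substitutes. For every $\varepsilon<1/4$ it is NP-hard to compute an $\varepsilon$-approximate coarse correlated equilibrium, even for two bidders with complete information and explicitly listed valuations. Hence, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no polynomial-time dynamics reach low regret, even if the bidders cooperate. For simultaneous first-price and second-price auctions with $m$ items we also prove an unconditional lower bound of $2^{\Omega(m)}$ demand queries. The first-price bound allows overbidding and extends to fractionally subadditive bidders at accuracy $\Theta(1/m)$. Finally, we embed every bimatrix game in a second-price auction with three bidders, and deduce that mixed Nash equilibria of inverse-polynomial accuracy require $2^{\Omega(\sqrt m)}$ bits of communication. These results answer questions of D\"utting, Henzinger, and Starnberger and of Roughgarden, Syrgkanis, and Tardos.
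\end{abstract}

\section{Introduction}

The VCG mechanism maximizes welfare in a combinatorial auction, but running it requires the solution of a hard optimization problem. One remedy is to accept only bids for which this problem is easy. With additive bids the mechanism becomes a separate second-price auction for each item, and it remains tractable up to gross substitutes bids. Bidders can then no longer report their valuations, so the mechanism is judged by its equilibria. These are often good: with additive bids and subadditive valuations they achieve a constant fraction of the optimal welfare \cite{BR11,FFGL13,DHS13}.

This remedy moves the computational burden from the auctioneer to the bidders. D\"utting, Henzinger, and Starnberger \cite{DHS13} showed that the existence of a pure Nash equilibrium is NP-hard to decide, and asked whether mixed Nash equilibria can be computed efficiently for subadditive valuations and additive bids. They proved their welfare bounds for coarse correlated equilibria, which have polynomial-time algorithms \cite{PR08,JL11} and arise from no-regret learning.

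Those algorithms, however, are polynomial in the number of strategies, and a bidder has exponentially many. Daskalakis and Syrgkanis \cite{DS16} proved that a bidder cannot efficiently achieve low regret against \emph{arbitrary} competing bids. This leaves open the possibility that bidders who all follow a suitable procedure reach an equilibrium quickly. Indeed, their hard instances have unit-demand valuations, for which even a pure equilibrium is easy to find \cite{CKS08}. The survey of Roughgarden, Syrgkanis, and Tardos \cite{RST17} asks whether simultaneous item auctions admit polynomial-time decentralized dynamics that lead to no-regret outcomes.

\pgraph{Our Contribution}
We answer both questions in the negative. Below, an $\varepsilon$-equilibrium is one in which no bidder can gain more than an $\varepsilon$ fraction of its value for all items.

Our main result (Theorem~\ref{thm:np}) is that computing an $\varepsilon$-coarse correlated equilibrium is NP-hard for every $\varepsilon<1/4$. It holds for every bidding space between additive and gross substitutes, with VCG or pay-your-bid payments. There are two bidders, and each valuation is an explicit list of bundles, so value and demand queries are trivial. The result covers centralized algorithms, and therefore all polynomial-time dynamics. It also covers mixed Nash and correlated equilibria, which are special cases.

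The difficulty is that under complete information neither a prior nor an adversary supplies a hard distribution of bids. An algorithm may correlate the bids, and it may exploit the many indifferences of a second-price auction. We avoid analyzing these possibilities. Instead we construct an auction in which the bidders compete for mutually exclusive prizes, and in which the answer to a Label Cover instance determines which bidder can secure its prize against \emph{every} competing bid. Every equilibrium then reveals the answer.

We next prove an unconditional bound (Theorem~\ref{thm:query}). In simultaneous first-price or second-price auctions with two subadditive bidders, finding an $\varepsilon$-coarse correlated equilibrium takes $2^{\Omega(m)}$ value and demand queries for some constant $\varepsilon>0$. For first-price auctions this needs no assumption about overbidding, and it holds for fractionally subadditive valuations when $\varepsilon=\Theta(1/m)$.

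Finally we count only communication. In this model approximate coarse correlated equilibria are easy to find, but mixed Nash equilibria are not. We show that a second-price auction with three subadditive bidders can simulate any bimatrix game, using only polylogarithmically many items in the size of the game. This gives a lower bound of $2^{\Omega(\sqrt m)}$ bits (Theorem~\ref{thm:comm}).

\begin{table}[t]
\centering
\caption{\small Complexity of equilibria in simultaneous second-price auctions with subadditive valuations. Entries in bold are new. The first column concerns deciding the existence of an exact equilibrium, and the other two concern finding an approximate one.}
\medskip
\begin{tabular}{lccc}
\hline
 & pure Nash & mixed Nash & coarse correlated\\
\hline
running time & NP-hard \cite{DHS13} & \textbf{NP-hard} & \textbf{NP-hard}\\
demand queries & exponential \cite{DFK15} & $\boldsymbol{2^{\Omega(m)}}$ & $\boldsymbol{2^{\Omega(m)}}$\\
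communication & exponential \cite{DFK15} & $\boldsymbol{2^{\Omega(\sqrt m)}}$ & polynomial\\
\hline
\end{tabular}
\end{table}

Several questions remain. We do not know whether coarse correlated equilibria of first-price auctions are tractable for submodular bidders with demand queries, or for fractionally subadditive bidders at constant accuracy. Our communication bound needs inverse-polynomial accuracy. Our results also leave room for efficient dynamics that achieve good welfare without reaching an equilibrium.

\pgraph{Related Work}
The Price of Anarchy of item bidding is studied in \cite{CKS08,BR11,HKMN11,FFGL13,ST13}, and that of VCG with richer bids in \cite{DHS13}. Dobzinski, Fu, and Kleinberg \cite{DFK15} prove an exponential communication bound for pure equilibria with subadditive bidders. Cai and Papadimitriou \cite{CP14} prove hardness of Bayes--Nash equilibria and identify obstacles to no-regret dynamics in the Bayesian game, where the prior supplies the hard distribution. Dynamics that guarantee welfare without reaching equilibrium appear in \cite{DS16,DK17}. Yang, Kumar, and Kroer \cite{YKK26} rule out efficient no-regret dynamics in a different model, with budgets across rounds, assuming hardness of PPAD.

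We borrow several ideas. Valuations that take only the values $0$, $1$, and $2$ are used in \cite{BR11,DFK15}. The contest between a bidder who needs many items and one who attacks a random item is the AND--OR game of \cite{HKMN11}. Our auctions resemble Colonel Blotto games, which are known to be hard when the payoffs are given by circuits \cite{BBD19}. Bundles are hidden from demand queries in \cite{BDO12}; we hide them using the $\varepsilon$-net argument of \cite{HW87}. Theorem~\ref{thm:comm} reduces from the lower bound of Babichenko and Rubinstein \cite{BR17}.

\section{Preliminaries}

\pgraph{Combinatorial Auctions}
There is a set $M=\{1,\dots,m\}$ of items. Agent $i$ has a monotone valuation $v_i:2^M\to\reals_{\ge0}$ with $v_i(\emptyset)=0$, and submits a bid $b_i$ of the same form. The mechanism chooses a partition $(X_1,X_2,\dots)$ of $M$ that maximizes $\sum_i b_i(X_i)$. Among optimal partitions it takes the one whose sequence of owners is lexicographically largest. The utility of agent $i$ is $u_i=v_i(X_i)-\pay_i$.

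Under \emph{VCG} payments, $\pay_i$ is the amount by which agent $i$'s presence reduces the declared welfare of the others. Under \emph{pay-your-bid} payments, $\pay_i=b_i(X_i)$. In both cases $0\le\pay_i\le b_i(M)$. With additive bids the two rules give simultaneous \emph{second-price} and \emph{first-price} auctions, with ties on an item resolved by a fixed priority. We identify an additive bid $b$ with a vector and call $b(M)$ its \emph{total}.

\pgraph{Valuation Compressions}
Bids are restricted to a class $B$. We use the classes $\OS\subset\OXS\subset\GS\subset\XOS\subset\CF$ from \cite{LLN06}. Here $\OS$ is the class of additive functions, $\XOS$ (fractionally subadditive) that of maxima of additive functions, and $\CF$ that of subadditive functions. A set $S$ is \emph{demanded} by $v$ at prices $p$ if it maximizes $v(S)-p(S)$. A function is in $\GS$ (gross substitutes) if, whenever $p\le p'$ and $S$ is demanded at $p$, some set demanded at $p'$ contains all items of $S$ whose price is unchanged \cite{KC82}.

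A bid is \emph{conservative} if $b_i(S)\le v_i(S)$ for all $S$. As in \cite{DHS13}, conservative bidding is a restriction of the strategy space, so it applies to deviations as well. We will use two simple facts. A monotone function whose values on nonempty sets lie in $[P,2P]$ is subadditive. For such a valuation every additive bid of total at most $P$ is conservative.

\pgraph{Solution Concepts}
A distribution $\mathcal B$ over bid profiles is an \emph{$\varepsilon$-coarse correlated equilibrium} ($\varepsilon$-CCE) if for every agent $i$ and every permitted bid $a_i$,
\[
\E_{b\sim\mathcal B}[u_i(b)]\ \ge\ \E_{b\sim\mathcal B}[u_i(a_i,b_{-i})]-\varepsilon\, v_i(M).
\]
By averaging, the inequality also holds for a random $a_i$ that is independent of $b$. If $\mathcal B$ is a product distribution, it is an \emph{$\varepsilon$-mixed Nash equilibrium} ($\varepsilon$-MNE), and then $a_i$ may also depend on $b_i$. In a sequence of bid profiles, every agent has average external regret at most $\varepsilon v_i(M)$ exactly when the uniform distribution on the sequence is an $\varepsilon$-CCE.

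All our valuations, and all new bids placed in our deviations, are integers. The results therefore hold both for real bids and for bids restricted to multiples of $1/D$, for any positive integer $D$. On such a grid exact mixed equilibria exist by Nash's theorem, so the problems we study always have solutions.

\pgraph{Models of Computation}
A valuation is \emph{explicit} if it is given as a list of bundles with values, and $v(S)$ is the largest value of a listed bundle contained in $S$. When we measure running time, bids are assumed to be represented so that the auction can be run in polynomial time.

A \emph{value query} returns $v(S)$. A \emph{demand query} returns the first set, in a fixed order, that is demanded at given nonnegative prices. For $v\in\XOS$, an \emph{XOS query} at $S$ returns an additive function $c\le v$ with $c(S)=v(S)$. In the \emph{communication model} each agent knows its own valuation, computation is free, and each agent must output its own mixed strategy.

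\section{Hardness Result for CCE and Minimization of External Regret}

We begin with the main result. It applies in particular to additive, OXS, and gross substitutes bids, the three classes for which \cite{DHS13} notes that the VCG outcome can be computed efficiently.

\begin{theorem}\label{thm:np}
Let $\varepsilon<1/4$. Suppose that $\OS\subseteq B\subseteq\GS$, that VCG or pay-your-bid payments are used, and that agents bid conservatively. Then it is NP-hard to compute an $\varepsilon$-CCE for two agents with explicit subadditive valuations. Moreover, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no randomized polynomial-time algorithm samples from an $\varepsilon$-CCE, or produces with probability $2/3$ a sequence of bids in which each agent $i$ has average external regret at most $\varepsilon v_i(M)$.
\end{theorem}

We reduce from Label Cover. An instance is a regular bipartite graph with sides $Y_1,Y_2$ of size $n$, together with a nonempty relation $\Pi_e\subseteq\mathbb Z_q\times\mathbb Z_q$ for each edge $e$. Its \emph{value} is the largest fraction of edges satisfied by a labeling of the vertices with elements of $\mathbb Z_q$. For every $\eta>0$ there is a $q$ for which it is NP-hard to distinguish value $1$ from value at most $\eta$ \cite{ALMSS98,Raz98,Feige98}. (The usual statement has a biregular graph. Cloning vertices equalizes the two sides without changing the value.)

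Add a set $Y_3$ of $n$ further variables. A \emph{test} consists of an edge $e=(y_1,y_2)$ and a variable $y_3\in Y_3$. Labels $a_1,a_2,a_3$ for these three variables \emph{satisfy} the test if $(a_1-a_3,\,a_2-a_3)\in\Pi_e$. The items are the pairs of a variable and a label:
\[
M=(Y_1\cup Y_2\cup Y_3)\times\mathbb Z_q,\qquad m=3nq.
\]
A bundle \emph{passes} a test if it contains items $(y_1,a_1),(y_2,a_2),(y_3,a_3)$ whose labels satisfy it. Note that $M$ passes every test.

The proof rests on two lemmata. The first shows the purpose of $Y_3$: a solution can be shifted at random, so that an opponent cannot predict which items it uses.

\begin{lemma}\label{lem:tests}
\begin{enumerate}
\item[(a)] If the value is $1$, there is a random set $A$ of $3n$ items that always passes every test and contains each item with probability $1/q$.
\item[(b)] If the value is at most $\eta$, then for every $T\ge1$, every bundle $D$ passes at most a fraction $|D|/(Tn)+T^3\eta$ of the tests.
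\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take a satisfying labeling $\sigma$ and a uniform $g\in\mathbb Z_q$. Let $A$ contain $(y,\sigma(y)+g)$ for each $y\in Y_1\cup Y_2$, and $(y,g)$ for each $y\in Y_3$.

For (b), call a variable \emph{long} if $D$ contains more than $T$ of its items. There are at most $|D|/T$ long variables, and each variable occurs in a fraction $1/n$ of the tests. So at most a fraction $|D|/(Tn)$ of the tests contain a long variable. Now give each variable a uniformly random label among those it has in $D$, or any label if it has none. A test that $D$ passes and that has no long variable is satisfied with probability at least $T^{-3}$. On the other hand, no labeling satisfies more than a fraction $\eta$ of the tests that contain a given $y_3$: subtracting the label of $y_3$ from all other labels gives a labeling of the original instance. The bound follows.
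\end{proof}

The second lemma says that a gross substitutes bid can beat a given price only on a small set of items that is fixed in advance.

\begin{lemma}\label{lem:gs}
Suppose that there are two agents, that one of them bids $b\in\GS$, and that $\lambda>0$. There is a set $D$ with $|D|\le b(M)/\lambda$ such that the following holds. If the other agent places an additive bid $a$ with $a_j\le\lambda$ for all $j$, then every item $j$ with $a_j=\lambda$ that the first agent wins lies in $D$.
\end{lemma}

\begin{proof}
Against an additive bid $a$, the first agent wins a set that $b$ demands at prices $a$. Let $D$ be the set it wins against the bid $\lambda$ on every item. Then $b(D)-\lambda|D|\ge0$, which gives the size bound.

Let $S$ be the set it wins against $a$. The tie-breaking rule has the same effect as adding $\xi2^{-j}$ to the price of each item $j$, where $|\xi|$ is sufficiently small and the sign of $\xi$ depends only on the agent's index. After this perturbation, $S$ and $D$ are the only sets demanded at prices $a$ and $(\lambda,\dots,\lambda)$, respectively. Passing from the first price vector to the second lowers no price, and leaves the price of $j$ unchanged when $a_j=\lambda$. By the gross substitutes property, every such $j\in S$ lies in $D$.
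\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
Fix an integer $J$ with $2\varepsilon+5/J<1/2$. Let $T=42J^4$ and $\eta=1/(JT^3)$, and let $q$ be the alphabet size for this $\eta$. Put $P=7J^3m$ and $Q=3Jq^2$. For nonempty $S$ define
\begin{align*}
v_1(S)&=\begin{cases}2P&\text{if $|M\setminus S|\le 2Q$ and $S$ passes every test,}\\ P&\text{otherwise,}\end{cases}\\
v_2(S)&=\begin{cases}2Q&\text{if $M\setminus S$ fails some test,}\\ Q&\text{otherwise.}\end{cases}
\end{align*}
Both valuations are monotone and subadditive. Since $q$ and $Q$ are constants, both can be written explicitly in polynomial time. For $v_1$, list the singletons and the qualifying bundles that omit at most $2Q$ items. For $v_2$, list the singletons and, for each test, those subsets of its $3q$ items whose complement fails it.

Consider any $\varepsilon$-CCE, and let $\pi_i$ be the probability that agent $i$ obtains value $v_i(M)$. The two events are mutually exclusive, so $\pi_1+\pi_2\le1$. Payments are nonnegative, so the expected utilities are at most $P+P\pi_1$ and $Q+Q\pi_2$.

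\emph{Case 1: the value is $1$.} Let $\theta=6J^2q$, and draw $A$ as in Lemma~\ref{lem:tests}(a). Let agent 1 deviate to the additive bid that is $\theta$ on the items of $A$ and $1$ on all other items. The total is at most $m+3n\theta\le P/J$, so the bid is conservative.

Fix any conservative bid $b_2$. Agent 2 wins a set that it demands at prices of at least $1$, so $|X_2|\le b_2(M)\le2Q$. By Lemma~\ref{lem:gs}, the items of $A$ that agent 2 wins lie in a set $D$ that does not depend on $A$, with $|D|\le2Q/\theta=q/J$. The set $A$ meets $D$ with probability at most $1/J$. When it does not, $X_1\supseteq A$ and agent 1 has value $2P$. The deviation therefore has expected utility at least $2P(1-1/J)-P/J$. The equilibrium condition gives
\[
\pi_1\ \ge\ 1-2\varepsilon-3/J\ >\ 1/2.
\]

\emph{Case 2: the value is at most $\eta$.} Let agent 2 choose a uniformly random test, and bid $q$ on each of the $3q$ items of its variables and $0$ elsewhere. The total is $Q/J$, so the bid is conservative.

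Fix any conservative bid $b_1$. By Lemma~\ref{lem:gs}, the items of the test that agent 1 wins lie in a set $D$ that does not depend on the test, with $|D|\le2P/q=42J^3n$. By Lemma~\ref{lem:tests}(b), $D$ passes the test with probability at most $2/J$. When $D$ fails it, so does $X_1$, and agent 2 has value $2Q$. The deviation therefore has expected utility at least $2Q(1-2/J)-Q/J$. The equilibrium condition gives $\pi_2\ge1-2\varepsilon-5/J$, and hence
\[
\pi_1\ \le\ 2\varepsilon+5/J\ <\ 1/2.
\]

The two ranges of $\pi_1$ are separated by a constant. We can compute $\pi_1$ from a list of bid profiles with probabilities, and we can estimate it from samples. A low-regret sequence is such a list. In each case we decide the Label Cover instance.
\end{proof}

\section{A Query Lower Bound for CCE with Additive Bids}

The preceding proof relies on conservative bidding, which is not usually assumed for first-price auctions. Without it, an equilibrium may be supported by high bids that never win. We now give a second construction that tolerates such bids and needs no complexity assumption.

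\begin{theorem}\label{thm:query}
Let $\varepsilon=2^{-28}$. Consider the first-price auction, with or without conservative bidding, or the second-price auction with conservative bidding. Every randomized algorithm that outputs an $\varepsilon$-CCE with probability at least $1/2$, for all pairs of subadditive valuations, makes $2^{\Omega(m)}$ value and demand queries. For the first-price auction the same bound holds for $(\varepsilon/m)$-CCE and XOS valuations, even if XOS queries are allowed.
\end{theorem}

We make no attempt to optimize the constants. Let
\[
\delta=2^{-15},\qquad \theta=48/\delta,\qquad d=512\,\theta/\delta.
\]
Let $n$ be the largest multiple of $2d$ with $(1+2^{56})n\le m$, and assume that $m$ is large. A set $C$ of $n$ items is the \emph{core}, and the other items, at least $2^{56}n$ of them, are \emph{spare}. Put
\[
k=n/(2d),\qquad P=n/512,\qquad Q=8n,\qquad t=\delta P=2^{-27}Q.
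\]

We need a family of bundles that is sparse, but contains one of the cheapest bundles at any prices. The following lemma is proved in Appendix~\ref{app:family}.

\begin{lemma}\label{lem:family}
There is a nonempty family $\F$ of $k$-subsets of $C$ such that
\begin{enumerate}
\item[(a)] every $U\subseteq C$ with $|U|\le n/32$ contains fewer than $4d$ members of $\F$, and
\item[(b)] for every price vector $p$, fewer than $2n^2(d/2)^k$ of the $k$-subsets $T$ of $C$ satisfy $p(T)<\min_{F\in\F}p(F)$.
\end{enumerate}
\end{lemma}

The members of $\F$ are the \emph{public targets}. Let $Z$ be a partition of $C$ into $d$ \emph{blocks} of size $2k$. The $k$-subsets of the blocks are the \emph{hidden targets}. Let $f^Z(S)=P$ if $S$ contains a public target, $f^Z(S)=P-1$ if $S$ contains a hidden target but no public one, and $f^Z(S)=0$ otherwise. For $\kappa\in\{1,n\}$ define
\begin{align*}
v_1^Z(S)&=\kappa P\cdot\one[S\ne\emptyset]+f^Z(S),\\
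v_2(S)&=\kappa Q\cdot\one[S\ne\emptyset]+Q\cdot\one[M\setminus S\text{ contains no public target}].
\end{align*}
We call the first summand of each valuation its \emph{flat term}. Let $v_1^0$ be defined like $v_1^Z$, but without hidden targets.

For $\kappa=1$ these valuations are subadditive. For $\kappa=n$ they are XOS, and XOS queries can be answered so that the answers for $v_1^Z$ and $v_1^0$ differ at $S$ only if the values do (Appendix~\ref{app:xos}). We use $\kappa=1$ for the first claim of the theorem and $\kappa=n$ for the second. In both cases the permitted regret of each agent is at most $t$.

The next two lemmata show that every equilibrium gives agent 1 a hidden target with constant probability, and that queries rarely find one.

\begin{lemma}\label{lem:reveal}
In each setting of Theorem~\ref{thm:query}, every approximate CCE for $(v_1^Z,v_2)$ satisfies
\[
\Pr[v_1^Z(X_1)\ne v_1^0(X_1)]\ge2^{-12}.
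\]
\end{lemma}

\begin{proof}
Let $\pi_1$ be the probability that $X_1$ contains a target of either kind, and $\pi_2$ the probability that it contains no public target. It suffices to show that $\pi_1+\pi_2\ge1+2^{-12}$. Let $W_i$ be the expected total of agent $i$'s bid. All deviations below have total at most $P$ for agent 1 and at most $Q$ for agent 2, so they are conservative.

\emph{Securing the flat term.} Suppose that an agent bids $t$ on a uniformly random spare item, and that its opponent's expected total is $W$. It loses this item with probability at most $W/(2^{56}nt)$. Its flat term is at most $nQ$. So the bid secures the flat term up to an expected loss of $2^{-29}W$, for a payment of at most $t$.

\emph{Bounding the bids.} We claim that
\begin{equation}\label{eq:totals}
W_1\le4P+2Q\pi_2\qquad\text{and}\qquad W_2\le3Q.
\end{equation}
In the second-price auction, conservative bidding gives $W_1\le2P$ and $W_2\le2Q$. In the first-price auction, let $R$ be the expected revenue, so that $W_1,W_2\le R$. Each agent can deviate to the bid on a spare item alone. Hence
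\[
\E[\pay_1]\le P\pi_1+2^{-29}R+2t,\qquad \E[\pay_2]\le Q\pi_2+2^{-29}R+2t.
\]
Adding these gives $R\le4P+2Q\pi_2\le3Q$, which proves \eqref{eq:totals}. In particular $2^{-29}W_i\le t$, so securing the flat term costs at most $2t$ in all. Both of the following deviations include this bid on a spare item.

\emph{Deviation of agent 2.} Let $w=\lfloor\sqrt n\rfloor$. Agent 2 draws $w$ core items uniformly and independently, bids $w$ on them, and bids $1$ on the other core items. These bids sum to at most $2n$.

Fix a bid $a$ of agent 1 with total at most $n/32$. Agent 1 wins core items only from $U=\{j\in C:a_j\ge1\}$. As $|U|\le n/32$, the set $U$ contains fewer than $4d$ public targets. At most $n/(32w)\le k/2$ items have $a_j\ge w$. So each of these targets has at least $k/2$ items that agent 2 wins if it draws them, and each draw hits one of those items with probability at least $1/(4d)$. Hence $X_1$ contains a public target with probability at most $4d\,e^{-w/(4d)}=o(1)$.

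The total of agent 1 exceeds $n/32$ with probability at most $32W_1/n$. The equilibrium condition therefore gives
\[
Q\pi_2\ \ge\ Q\,(1-32W_1/n-o(1))-2n-3t.
\]
By \eqref{eq:totals}, $32W_1/n\le1/4+512\pi_2$. Thus $513\pi_2\ge1/2-3t/Q-o(1)$, and so $\pi_2\ge2^{-11}$.

\emph{Deviation of agent 1.} Agent 1 bids $\theta$ on each item of a uniformly random block. These bids sum to $2k\theta=\delta P$. It wins a hidden target unless the opposing bids on that block sum to at least $k\theta$. This has probability at most $W_2/(dk\theta)\le48/\theta=\delta$. The equilibrium condition gives
\[
P\pi_1\ \ge\ (P-1)(1-\delta)-\delta P-3t,
\]
so $\pi_1\ge1-6\delta\ge1-2^{-12}$. Together with $\pi_2\ge2^{-11}$ this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:hide}
Let $Z$ be uniformly random and let $\beta=2dn^22^{-k}$. Any fixed value, demand, or XOS query has different answers for $v_1^Z$ and $v_1^0$ with probability at most $\beta$.
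\end{lemma}

\begin{proof}
Say that prices $p\ge0$ \emph{expose} $Z$ if some hidden target $T$ has $p(T)<p(F^*)$, where $F^*$ is a cheapest public target. A fixed $k$-subset of $C$ is a hidden target with probability $d\binom{2k}{k}/\binom nk\le d\cdot d^{-k}$. By Lemma~\ref{lem:family}(b), a fixed $p$ exposes $Z$ with probability at most $\beta$.

Suppose that $p$ does not expose $Z$. A set $S$ on which the two valuations differ contains a hidden target $T$ and no public one. Under either valuation its utility is at most
\[
\kappa P+P-1-p(T)\ <\ \kappa P+P-p(F^*).
\]
So $S$ is not demanded, and the two valuations demand the same sets at $p$. This handles demand queries. If the valuations differ at a set $S$, then the indicator vector of $M\setminus S$ exposes $Z$. This handles value and XOS queries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:query}]
Let $Z$ be uniformly random. The valuation $v_2$ does not depend on $Z$. Consider an algorithm that makes at most $N$ queries, and fix its random choices. Run it on $(v_1^0,v_2)$ for at most $N$ queries, and let $\mathcal B_0$ be its output, if there is one. By Lemma~\ref{lem:hide}, the run on $(v_1^Z,v_2)$ is identical except with probability $N\beta$.

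The distribution $\mathcal B_0$ does not depend on $Z$. By Lemma~\ref{lem:hide}, the quantity $\Pr_{\mathcal B_0}[v_1^Z(X_1)\ne v_1^0(X_1)]$ has expectation at most $\beta$ over $Z$. By Markov's inequality and Lemma~\ref{lem:reveal}, $\mathcal B_0$ is an approximate CCE for $(v_1^Z,v_2)$ with probability at most $2^{12}\beta$. So the algorithm succeeds with probability at most $(N+2^{12})\beta$. Since $\beta=2^{-\Omega(m)}$, the theorem follows.
\end{proof}

\section{A Communication Lower Bound for MNE with Additive Bids}

Theorem~\ref{thm:query} has no analogue for communication. Suppose that values and bids are integers bounded by a polynomial in $m$. Each agent can then run multiplicative weights \cite{LW94} over its $2^{O(m\log m)}$ conservative bids and announce one sampled bid per round. With high probability this yields an $\varepsilon$-CCE after polynomially many rounds in $m$ and $1/\varepsilon$. We end by showing that mixed Nash equilibria stay hard even when computation is free.

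\begin{theorem}\label{thm:comm}
Suppose that $B=\OS$, that VCG payments are used, and that agents bid conservatively. Every randomized protocol that finds a $1/(4m^2)$-MNE with probability at least $2/3$, for three agents with subadditive valuations, communicates $2^{\Omega(\sqrt m)}$ bits.
\end{theorem}

The theorem follows from an embedding of arbitrary two-player games.

\begin{proposition}\label{prop:embed}
Let $(G_1,G_2)$ be a two-player game with strategy sets $\{0,1\}^\ell$ and payoffs in $[0,1]$, and let $0<\alpha\le1$. There is a second-price auction with $m=O(\ell^2/\alpha)$ items and three subadditive agents with the following properties. For $i=1,2$ the valuation $v_i$ depends on the game only through $G_i$, and $v_3$ does not depend on it. There are fixed maps from the bids of agents 1 and 2 to $\{0,1\}^\ell$ that send every $1/(4m^2)$-MNE under conservative bidding to an $\alpha$-approximate Nash equilibrium of $(G_1,G_2)$.
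\end{proposition}

In the construction, an agent writes a bit of its strategy by winning one item from a large set. Its opponent wins the rest of the set, and reads the bit from the item that is missing.

For $i\in\{1,2\}$ write $i'=3-i$, and let $G_i(x,y)$ be the payoff of player $i$ for playing $x$ against $y$. Put
\[
\gamma=\lceil1000\ell/\alpha\rceil,\qquad L=\lceil4000\ell/\alpha\rceil,\qquad r=15\gamma.
\]
The items form $2\ell$ disjoint \emph{channels} $C_{i,h}$, for $i\in\{1,2\}$ and $h\in\{1,\dots,\ell\}$. Each channel has $L$ items labeled $0$ and $L$ items labeled $1$, so $m=4\ell L$. Agent $i$ is the \emph{writer} of $C_{i,h}$, and agent $i'$ is its \emph{reader}. Agent 3 is additive, with value $r$ for every item.

The valuation of agent $i\in\{1,2\}$ for a bundle $S$ is the sum of the following terms.
\begin{itemize}
\item For each channel $C$ that it writes, $25\gamma\cdot\one[S\cap C\ne\emptyset]$.
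\item For each channel $C$ that it reads, $(r+1)|S\cap C|+300\gamma\cdot\one[S\cap C\ne\emptyset]+300\gamma\cdot\one[C\subseteq S]$.
\item The \emph{game term} $\gamma\cdot\one[S\ne\emptyset]+g_i(S)$.
\end{itemize}
Here $g_i(S)$ is the maximum of $\lfloor\gamma G_i(x,y)\rfloor$ over the pairs $(x,y)$ that $S$ supports, and $0$ if there are none. The bundle $S$ \emph{supports} $(x,y)$ if, for every $h$, it contains some item of $C_{i,h}$ labeled $x_h$ and all items of $C_{i',h}$ labeled $1-y_h$.

Every term is monotone and subadditive. All three valuations are at most $15\gamma m\le4m^2$, so in a $1/(4m^2)$-MNE no agent can gain more than $1$. We fix such an equilibrium. An agent's \emph{profit} from a channel is that channel's term minus the agent's payments for its items.

The function $g_i$ vanishes on subsets of a single channel. Conservative bidding therefore implies the following for each channel.
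\begin{enumerate}
\item[(C1)] The writer's bids sum to at most $26\gamma$, so at most one of them exceeds $13\gamma$.
\item[(C2)] The reader's bids $a_j$ satisfy $\sum_j(a_j-r-1)^+\le601\gamma$. The bids of agent 3 are at most $r$.
\end{enumerate}
We map a bid of agent $i$ to the string whose $h$-th bit is the label of the item of $C_{i,h}$ on which the bid is largest, taking the first such item in case of a tie.

Two changes to a bid keep it conservative. The first is to replace the bids on some channels by bids that are conservative for those channels' own terms; this is safe because the game term is monotone. The second is to \emph{raise} all bids on the channels one reads to at least $r+1$; this is safe because those items have marginal value at least $r+1$.

For an item $j$, let $z_j$ be the highest bid and let $p_j$ be the highest bid of the two agents other than the writer. We prove three lemmata. The first says that writing costs little more than $r$, and the other two imply that it cannot cost much less.

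\begin{lemma}\label{lem:write}
Suppose that the writer of a channel bids $25\gamma$ on a uniformly random item with a given label, and $0$ on the rest of the channel. Against any conservative bids, it wins this item with probability at least $1-70/L$, and its expected profit from the channel is at least $10\gamma-1-601\gamma/L\ge9\gamma$.
\end{lemma}

\begin{proof}
By (C2), $p_j\le r+1+e_j$ for some $e_j\ge0$ with $\sum_je_j\le601\gamma$. The bid on item $j$ loses only if $e_j\ge10\gamma-1\ge9\gamma$, which holds for at most $70$ items. The profit is $(25\gamma-p_j)^+\ge10\gamma-1-e_j$.
\end{proof}

\begin{lemma}\label{lem:spread}
For every item $j$, the writer's bid on $j$ exceeds $13\gamma$ with probability less than $9/10$.
\end{lemma}

\begin{proof}
Suppose otherwise, and let $C$ be the channel of $j$. Let the reader replace its bids on $C$ by $27\gamma$ on $j$ and $r+1$ on the other items. It then always wins $j$. By (C1) and (C2), it wins all of $C$ with probability at least $9/10$.

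Consider the additive part of its profit, which is $r+1$ minus the price for each item won. On the items other than $j$ the new bid makes this part as large as possible, and on $j$ it loses at most $11\gamma$. The terms for winning a nonempty set are secured, and the reader's function $g_i$ falls by at most $\gamma$. So the equilibrium probability $\pi$ that the reader wins all of $C$ satisfies $300\gamma\pi+1\ge270\gamma-12\gamma$. Hence $\pi\ge4/5$.

It follows that the writer's expected profit from $C$ is at most $5\gamma$. The bid of Lemma~\ref{lem:write} increases this to at least $9\gamma$, and lowers the game term by at most $2\gamma$. The gain is at least $2\gamma>1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:floor}
We have $\Pr[z_j\le13\gamma\text{ for some }j]\le3/(2\gamma)$ and $\sum_j\E[(r-p_j)^+]\le225$.
\end{lemma}

\begin{proof}
By bidding $r$ on every item, agent 3 gains at least the sum of $(r-z_j)^+$ over the items that it loses in equilibrium. By raising, a reader keeps the items that it wins, at the same prices. It gains at least the sum of $(r-z_j)^+$ over the items that it reads and loses in equilibrium. Every item is lost by agent 3 or by its reader. Adding the three equilibrium conditions gives
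\[
\sum_j\E[(r-z_j)^+]\le3.
\]
The first claim follows by Markov's inequality.

If the writer bids at most $13\gamma$ on $j$, then $(r-z_j)^+\ge\min\{2\gamma,(r-p_j)^+\}\ge\frac2{15}(r-p_j)^+$. This event is independent of $p_j$, and by Lemma~\ref{lem:spread} it has probability at least $1/10$. So $\E[(r-p_j)^+]\le75\,\E[(r-z_j)^+]$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:embed}]
Fix $i\in\{1,2\}$. Let $x$ and $y$ be the independent random strings to which the bids of $i$ and $i'$ are mapped. Let $\phi_i$ be the expected number of channels that $i$ writes and in which it wins nothing.

We first bound the equilibrium utility of agent $i$ from above. Its profit from a channel that it writes is $0$ if it wins nothing there. Otherwise the profit is at most $10\gamma+\sum_j(r-p_j)^+$, where $j$ ranges over the channel. By Lemma~\ref{lem:floor}, these channels contribute at most
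\begin{equation}\label{eq:up1}
10\gamma(\ell-\phi_i)+225.
\end{equation}
Next suppose that all $z_j$ exceed $13\gamma$ and that $i'$ wins an item in each channel it writes. By (C1), a writer can then win only the item of the channel on which it bids most. So $X_i$ has no item of $C_{i,h}$ labeled $1-x_h$, and it misses an item of $C_{i',h}$ labeled $y_h$. It therefore supports no pair other than $(x,y)$. Our supposition fails with probability at most $3/(2\gamma)+\phi_{i'}$, so the expected game term is at most
\begin{equation}\label{eq:up2}
\gamma+\gamma\,\E[G_i(x,y)]+\gamma\phi_{i'}+3/2.
\end{equation}

Now let $x'$ be either a fixed string or $x$ itself. Let agent $i$ raise its bids on the channels that it reads, and on each $C_{i,h}$ use the bid of Lemma~\ref{lem:write} with label $x'_h$. Its profit from the channels that it reads does not fall. The channels that it writes contribute at least
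\begin{equation}\label{eq:low1}
\ell\,(10\gamma-1-601\gamma/L).
\end{equation}
By (C1) and (C2), it wins all of $C_{i',h}$ except possibly the item on which $i'$ bids most, which is labeled $y_h$. So its bundle is nonempty, and it supports $(x',y)$ except with probability $70\ell/L$. The expected game term is at least
\begin{equation}\label{eq:low2}
\gamma+\gamma\,\E[G_i(x',y)]-1-70\gamma\ell/L.
\end{equation}

The sum of \eqref{eq:low1} and \eqref{eq:low2} exceeds that of \eqref{eq:up1} and \eqref{eq:up2} by at most $1$. Dividing by $\gamma$, we obtain
\begin{equation}\label{eq:main}
\E[G_i(x',y)]-\E[G_i(x,y)]+10\phi_i-\phi_{i'}\ \le\ \frac{671\ell}{L}+\frac{230\ell}{\gamma}\ \le\ \frac\alpha2.
\end{equation}
Taking $x'=x$ gives $10\phi_i-\phi_{i'}\le\alpha/2$ for both values of $i$, so $\phi_1,\phi_2\le\alpha/18$. Substituting this into \eqref{eq:main} shows that no fixed $x'$ improves player $i$'s payoff by more than $\alpha$.
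\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
By \cite[Theorem 2.1]{BR17}, there is a constant $\alpha_0>0$ such that finding an $\alpha_0$-approximate Nash equilibrium of a $2^\ell\times2^\ell$ game takes $2^{\Omega(\ell)}$ bits of randomized communication, when each player knows only its own payoffs. Apply Proposition~\ref{prop:embed} with $\alpha=\alpha_0/2$, so that $m=O(\ell^2)$.

The two players can construct $v_1$ and $v_2$ without communicating, and either of them can simulate agent 3. A protocol for the auction thus gives each player its own strategy in an $\alpha$-approximate equilibrium. If both must learn the whole profile, they exchange $O(\ell)$ samples from their strategies. This costs $O(\ell^2)$ bits and yields an $\alpha_0$-approximate equilibrium with high probability \cite{LMM03}. So the protocol communicates $2^{\Omega(\ell)}=2^{\Omega(\sqrt m)}$ bits.
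\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:family}}\label{app:family}

Put each $k$-subset of $C$ into $\F$ independently with probability $\rho=(2/d)^k$. Recall that $n=2dk$.

For (a), fix $U$ with $|U|\le n/32$. The expected number of members of $\F$ inside $U$ is
\[
\mu\ \le\ \rho\left(\frac{en}{32k}\right)^k=\left(\frac e8\right)^k\ \le\ 2^{-k}.
\]
There are at least $4d$ of them with probability at most $\mu^{4d}\le2^{-2n}$. By a union bound over $U$, property (a) fails with probability at most $2^{-n}$.

For (b), call a family of $k$-subsets a \emph{range} if it has the form $\{T:p(T)<\tau\}$ for some $p$ and $\tau$. Ranges are traces of halfspaces in $\reals^n$ on at most $2^n$ points. Halfspaces have VC dimension $n+1$, so by Sauer's lemma there are at most $(2^n+1)^{n+1}\le2^{2n^2}$ ranges. A range with at least $2n^2/\rho$ members is disjoint from $\F$ with probability at most $e^{-2n^2}$. So, except with probability $(2/e)^{2n^2}$, the family $\F$ meets every such range.

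In this event $\F$ is nonempty, because the range of all $k$-subsets has at least $(2d)^k\ge2n^2/\rho$ members. The range $\{T:p(T)<\min_{F\in\F}p(F)\}$ is disjoint from $\F$, so it has fewer than $2n^2/\rho=2n^2(d/2)^k$ members. Both properties thus hold together with positive probability. \qed

\section{The Valuations with $\kappa=n$ Are XOS}\label{app:xos}

Each of these valuations has the form $v(S)=nH\cdot\one[S\ne\emptyset]+f(S)$, where $H\in\{P,Q\}$ and $f$ is monotone, takes values in $[0,H]$, and depends only on $S\cap C$. For nonempty $S$, choose a nonempty $T\subseteq S$ with $|T|\le n$ and $v(T)=v(S)$. Let $c$ be the additive function with value $v(S)/|T|$ on each item of $T$ and $0$ elsewhere. Then $c(S)=v(S)$.

If $R\supseteq T$, then $c(R)=v(T)\le v(R)$. For any other nonempty $R$,
\[
c(R)\ \le\ (1-1/n)(n+1)H\ \le\ nH\ \le\ v(R).
\]
So $c\le v$, and $v$ is XOS.

To answer an XOS query for agent 1, let $T$ be the first public target in $S$ if there is one, otherwise the first hidden target in $S$ if there is one, and otherwise the first item of $S$. With this rule, the answers for $v_1^Z$ and $v_1^0$ agree whenever $v_1^Z(S)=v_1^0(S)$. \qed

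\end{document}
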